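\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bS}{\mathbf{\Sigma}^0}
\newcommand{\bP}{\mathbf{\Pi}^0}
\newcommand{\bD}{\mathbf{\Delta}^0}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\subjclass[2020]{Primary 03E15, Secondary 05C15}
\title{Wadge games and the $2n+1$ problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the finite Borel chromatic numbers of graphs generated by $n$ Borel functions have no bound linear in $n$. This solves the $2n+1$ problem in the negative.
\end{abstract}

\maketitle

\section{Introduction}

A central theme of descriptive combinatorics is to find out which bounds of finite graph theory survive when colorings have to be Borel (see \cite{KM} for a survey). One of the oldest test questions concerns graphs of bounded out-degree.

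The graph \emph{generated} by Borel functions $F_1,\dots,F_n$ on a Polish space joins $x$ to $F_i(x)$ whenever these points differ. Such a graph has chromatic number at most $2n+1$. Its \emph{Borel chromatic number} $\chi_B$, the least number of colors in a Borel coloring, can be infinite: by the Galvin--Prikry theorem this happens for the shift graph. The \emph{$2n+1$ problem} asks whether $\chi_B\le 2n+1$ whenever $\chi_B$ is finite. It goes back to Kechris--Solecki--Todor\v{c}evi\'c \cite{KST} and is Problem~5.8 of \cite{KM}.

The bound $3^n$ was proved in \cite{KST}. Palamourdas \cite{Pal} improved it to $\binom{n+2}{2}$ and settled the case $n=2$, and a subquadratic bound appears in \cite{Sub}. Two recent results support a positive answer. Pelayo-G\'omez \cite{PG} showed that $2n+1$ colors suffice for measurable colorings (see also \cite{BHSW}), and Chen \cite{Chen} showed that they suffice for Borel colorings when the functions are bounded-to-one. In particular, bounded degree constructions such as those of Marks \cite{Marks} and Greb\'ik--Vidny\'anszky \cite{GV} cannot give a counterexample. We prove that the answer is nevertheless negative, and that no linear bound holds.

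\begin{theorem}\label{t:main}
For every $C$ and all sufficiently large $n$, there are $n$ continuous functions on the Cantor space generating a graph $\mathcal G$ with
\[Cn<\chi_B(\mathcal G)<\aleph_0.\]
\end{theorem}

The example is explicit. Its vertices are the proper $k$-colorings of the rooted $n$-ary tree, for a large $k$, and $F_i$ passes to the subtree of the $i$-th child of the root. We call it $\mathcal G_{k,n}$. The color of the root is a continuous $k$-coloring of $\mathcal G_{k,n}$, so only the lower bound needs proof.

Our argument has two limitations. It uses Ramsey's theorem repeatedly and gives no useful rate of growth. Also, the $F_i$ have uncountable fibers, and we do not treat finite-to-one functions.

Here is an outline of the proof. Given a Borel $m$-coloring $f$, we find $o(m)$ Lipschitz maps such that every $x$ has the same color as one of its images. As in \cite{Marks}, a fixed point then produces a monochromatic edge.

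To find the maps, we first ask how complicated a choice between given colors $f$ can imitate. By determinacy, each failure to imitate restricts the possible values of $f(x)$. Ramsey's theorem and expanders turn these restrictions into the required maps, unless there is a \emph{tie}: the restrictions are just one step more complicated than what $f$ can imitate.

Second, we rule out ties, which come in three kinds. The first is handled by the Galvin--Prikry theorem and the second by a density argument. The third leads to an online problem about finite words.

\section{Preliminaries}

Fix $k\ge3$ and $n\ge 1$. Let $X_j$ be the set of vertices of $\mathcal G_{k,n}$ with root color $j$; we call $j$ their \emph{type}. Fix a nonempty set $J$ of types and let $X=\bigcup_{j\in J}X_j$.

A map is \emph{Lipschitz} if, for all $t$, the first $t$ levels of its argument determine the first $t$ levels of its value. It is a \emph{contraction} if they determine the first $t+1$ levels. A contraction of a finite product of spaces $X_j$ into itself has a fixed point. We use Borel determinacy in the following form, where $Y,Y'$ are $X$ or such products:
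\begin{itemize}
\item[(D)] If $Z\subseteq Y\times Y'$ is Borel, then either there is a Lipschitz $g$ with $(x,g(x))\in Z$ for all $x\in Y$, or there is a contraction $z$ with $(z(y),y)\notin Z$ for all $y\in Y'$.
\end{itemize}
Consider classes of Borel subsets of $X$ that are closed under complements and continuous preimages. By Wadge's lemma any two are comparable under inclusion, and each either contains $\bS_\xi$ or is contained in $\bD_\xi$.

A \emph{$\xi$-guess} is a sequence of maps $\pi_0,\pi_1,\dots$ from $X$ to a countable set, with $\bD_\xi$ fibers and $\pi_0$ constant, such that the number of changes in $(\pi_t(x))_t$ is bounded independently of $x$. Write $\pi$ for its limit. Any union of fibers of $\pi$ is a finite Boolean combination of $\bS_\xi$ sets. For an algebra $\cA$ of Borel sets, let $M_\xi(\cA)$ consist of the sets $\{x:x\in\pi(x)\}$ given by $\xi$-guesses with values in $\cA$. This is an algebra containing $\cA$ and $\bS_\xi$. Let $\Gamma(r)\subseteq M_\xi(\cA)$ be the class obtained from guesses that start with $\emptyset$ and change at most $r$ times.

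Such operations are standard in the analysis of the Wadge hierarchy \cite{Wadge,KiMo}. The next lemma is a form of results of Hausdorff--Kuratowski and Wadge.

\begin{lemma}\label{l:mix}
Let $\xi>1$ and suppose that $M_\zeta(\cA)=\cA$ for all $1\le\zeta<\xi$. If $X$ is covered by countably many $\bS_\xi$ sets, on each of which $A$ agrees with a member of $\cA$, then $A\in\cA$. In particular, $\bD_\xi\subseteq\cA$.
\end{lemma}

\begin{proof}
Call $Z$ \emph{fine} if $A$ agrees on $Z$ with a member of $\cA$. If $\zeta<\xi$, $C_l\in\bD_\zeta$, and the sets $Z\cap C_l$ and $Z\setminus\bigcup_lC_l$ are all fine, then $Z$ is fine. Cover $X$ by fine sets $P_l\in\bP_{\zeta_l}$ with $\zeta_l<\xi$, and suppose that $X$ is not fine.

If $\xi=\zeta+1$, take a finer Polish topology contained in $\bS_\zeta$ in which all $P_l$ are closed \cite[22.18]{Kechris}. The union $O$ of the fine open sets is not $X$. By the Baire category theorem there are an open $W$ and an $l$ with $\emptyset\ne W\setminus O\subseteq P_l$. Then $W$ is fine, a contradiction.

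If $\xi$ is a limit, take for each $l$ a complete separable metric $d_l$ whose topology is finer than the original, is contained in $\bS_{\zeta_l+1}$, and makes $P_l$ clopen. Choose decreasing non-fine sets $Z_l$ disjoint from $P_l$, with $d_i$-diameter below $2^{-l}$ for $i\le l$. Points chosen from them converge in every $d_i$ to a common limit, which lies in no $P_i$. This is again a contradiction.
\end{proof}

We need two finite tools. The first is the basic step in the construction of approximately stable committees by Jiang--Munagala--Wang \cite{JMW}.

\begin{lemma}\label{l:groups}
Let $G\ge1$, let $B$ be finite with $|B|\ge4G$, and let $\cX\subseteq\Z^B$ be finite and nonempty. There is $\gamma\in\Z^B$ such that:
\begin{enumerate}
\item every $x\in\cX$ exceeds $\gamma$ in at most $8G$ coordinates;
\item there are at least $|B|/(4G)$ disjoint $G$-subsets of $B$, called \emph{groups}, on each of which some member of $\cX$ is at least $\gamma$.
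\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=\lfloor|B|/(4G)\rfloor$. For any distribution on $\cX$, one sample exceeds the maximum of $q$ independent samples in at most $|B|/(q+1)\le4G$ coordinates on average. By the minimax theorem there is a random $q$-tuple whose maximum is exceeded by each $x\in\cX$ in at most $4G$ coordinates on average. Let $\gamma_a$ be an attained median of the $a$-th coordinate of this maximum. Then (1) holds. Some $q$-tuple has maximum at least $\gamma$ on half of $B$. Sort these coordinates according to a member attaining the maximum and cut each part into groups. At most $qG\le|B|/4$ coordinates are left over.
\end{proof}

\begin{lemma}\label{l:exp}
For every $\eps>0$ there are $s$ and $\delta_0>0$ such that every sufficiently large finite set $B$ can be joined to at most $\eps|B|$ \emph{servers}, each of degree at most $s$, with the following property. If elements of $B$ arrive and depart, with at most $\delta_0|B|$ present at a time, then each can be matched on arrival to a free adjacent server, which it keeps until it departs.
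\end{lemma}

\begin{proof}
Standard unbalanced expanders of bounded degree give graphs in which every $Y\subseteq B$ with $|Y|\le2\delta_0|B|$ has at least $2|Y|$ neighbors. By Feldman--Friedman--Pippenger \cite[Proposition~1]{FFP}, such expansion implies the stated matching property.
\end{proof}

\section{Large chromatic number from Wadge games}

Let $f$ be a Borel function on $X$ that takes the same finite set $R$ of values on every $X_j$, $j\in J$. We call these values \emph{letters}. Fix $0<\eps<1$. A set $B\subseteq R$ is \emph{cheap} if the following holds for all but at most $|B|$ types $j\in J$. There are at most $\eps|B|$ Lipschitz maps $g$, each from $X_j$ to some $X_{j'}$ with $j'\in J\setminus\{j\}$, such that whenever $f(x)\in B$, one of them satisfies $f(g(x))=f(x)$.

\begin{theorem}\label{t:cover}
There is $b_*$, depending only on $\eps$, such that every set of at least $b_*$ letters has a nonempty cheap subset.
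\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $m=\lfloor(n-b_*)/\eps\rfloor$ and $k=2^m(m+2)$. Suppose that $f$ is a Borel $m$-coloring of $\mathcal G_{k,n}$. Choose a set $J$ of $m+2$ types on which $f$ has the same range $R$. Split $R$ into cheap sets and fewer than $b_*$ single letters. Each single letter is handled by a constant map.

Some $j\in J$ is exceptional for none of the cheap sets. Thus there are Lipschitz maps $g_1,\dots,g_n$ on $X_j$, with values of types other than $j$, such that every $x\in X_j$ has $f(g_i(x))=f(x)$ for some $i$. The map sending $x$ to the tree with root color $j$ and subtrees $g_1(x),\dots,g_n(x)$ is a contraction of $X_j$. Its fixed point has the color of one of its neighbors. Hence $m<\chi_B(\mathcal G_{k,n})\le k$, and $\eps$ was arbitrary.
\end{proof}

The rest of the paper proves Theorem \ref{t:cover}. Suppose that there is a sequence of counterexamples $(X,f,B)$ with $b=|B|\to\infty$, so that no nonempty subset of $B$ is cheap. A \emph{constant} does not depend on the term of the sequence, and a set is \emph{large} if its size tends to infinity. We freely pass to subsequences and replace $B$ by large subsets, keeping the notation $B=\{1,\dots,b\}$.

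\subsection{Tasks and refutations}

A \emph{task} is a family of pairwise disjoint Borel sets $A_a\subseteq X$ indexed by letters. A type $j$ \emph{performs} it if some Lipschitz $g\colon X\to X_j$ has $f(g(x))=a$ for all $a$ and $x\in A_a$. A \emph{pattern} is a collection of tasks. For classes of sets $\Gamma_a$, the pattern $(\Gamma_a)$ consists of the tasks with $A_a\in\Gamma_a$. A pattern is \emph{realized} if a single type performs all of its tasks.

Every pattern below is closed under the following operation: for each $j\in J$ pull back one of its tasks by a contraction $X_j\to X$, and take the union over $j$. So by (D), a pattern that is not realized contains a \emph{refutation}, that is, a task $(E_a)$ such that
\[\textstyle\bigcup_aE_a=X\quad\text{and}\quad f\ne a\text{ on }E_a.\]

A task is \emph{available} if it belongs to a realized pattern, or if one of its sets is $X$ (then a constant map performs it). Tasks $(A^i_a)_a$ \emph{cover} sets $L_a$ if $L_a\subseteq\bigcup_iA_a^i$ for all $a$. If at most $\eps|B'|$ available tasks cover $(f^{-1}(a))_{a\in B'}$, then $B'$ is cheap: the only exceptional types are those used to perform the tasks.

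A \emph{list} is a family of sets $L_a\supseteq f^{-1}(a)$. The \emph{width} of a family of sets is the largest number of them containing one point. Two observations will be used often.
\begin{itemize}
\item[(L1)] If no $K$ letters realize $(\Gamma_a)$, then there is a list of width less than $K$ in which $X\setminus L_a$ is a finite union of sets from $\Gamma_a$. Indeed, take the union of refutations over all $K$-sets.
\item[(L2)] Suppose that $(\Gamma_a)$ is realized, that sets $L_a\in\Gamma_a$ have width $r$, and that $\Gamma_a$ is closed under intersection with Boolean combinations of the $L_c$, $c<a$. Then $r$ available tasks cover $(L_a)$: the $i$-th gives $x$ the $i$-th letter $a$ with $x\in L_a$.
\end{itemize}

\subsection{Finding a tie}

Let $\cX\subseteq\Z^B$ be finite and nonempty. A \emph{plan} on $B'\subseteq B$ of size $d\ge1$ consists of vectors $y^1,\dots,y^d\in\cX$, possibly repeated, and a rule. For each $x\in\cX$ the rule assigns at most one letter of $B'$ to each $i\le d$, so that:
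\begin{itemize}
\item whether $a$ is assigned to $i$ depends only on the truncation $\min(x,y^i_a-1)$, taken coordinatewise;
\item every $a\in B'$ with $x_a\ge\max_iy^i_a$ is assigned.
\end{itemize}
A \emph{$p$-tie} on $B'$ is a vector $y\in\cX$ such that every $x\in\cX$ has $x_a>y_a+1$ for at most $p$ letters $a\in B'$. The following finite statement is proved in Section \ref{s:plans}.

\begin{theorem}\label{t:plans}
For every $\eps>0$ there is $p$ such that, for every $K$ and every sufficiently large finite $B$, each $\cX$ as above has a plan of size at most $\eps|B'|$ on some $B'\subseteq B$, or a $p$-tie on some $K$ letters.
\end{theorem}

\begin{lemma}\label{l:transfer}
Let $T\subseteq\Z$ be finite and let $(\Gamma_t)_{t\in T}$ be increasing classes, the least being $\{\emptyset\}$. Let $\cX$ consist of the $u\in T^B$ for which $(\Gamma_{u_a})$ is realized. A plan $y^1,\dots,y^d$ on $B'$ yields $d$ tasks $(A_a^i)_a$ covering $(f^{-1}(a))_{a\in B'}$. Here $A^i_a$ is a Boolean combination of sets from $\Gamma_t$, where $t\in T$ is least with $t\ge y^i_a-1$, and the number of sets used is bounded in terms of $d$ and $|B'|$.
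\end{lemma}

\begin{proof}
Let $T'$ consist of these $t$, $\min T$ and $\max T$. Fix a refutation $(E^u_a)$ for every $u\in(T')^{B'}$ that is not realized. For $x\in X$ and $a\in B'$, let $\sigma_a(x)$ be the largest $t\in T'$ such that $x\notin E^u_a$ whenever $u_a\le t$. Put $\sigma_a=\min T$ outside $B'$. Since refutations cover $X$, we have $\sigma(x)\in\cX$. Also $\sigma_a(x)=\max T$ if $f(x)=a\in B'$, and $\{\sigma_a\ge t\}$ is a Boolean combination of boundedly many sets from $\Gamma_t$. Apply the rule of the plan to $\sigma(x)$.
\end{proof}

Let $\cA_0=\{\emptyset\}$. For $1\le t<\omega$, let $\cA_t$ consist of the sets determined by the first $t$ levels. Take unions at limit ordinals. For $t\ge\omega$ let $\cA_{t+1}=M_{\xi(t)}(\cA_t)$, where $\xi(t)$ is least such that this algebra is strictly larger than $\cA_t$. Stop at an ordinal $t_*$ for which $f$ is $\cA_{t_*}$-measurable. For $t\ge\omega$ the algebras $\cA_t$ are closed under continuous preimages.

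\begin{proposition}\label{p:tie}
We may assume that there are ordinals $\omega\le t_1\le\dots\le t_b<t_*$, all equal or all distinct, such that $(\cA_{t_a})$ is realized on $B$ and no $p+1$ letters realize $(\cA_{t_a+1})$.
\end{proposition}

\begin{proof}
The vectors of ordinals $u_a\le t_*$ with $(\cA_{u_a})$ realized are closed under suprema of chains, as there are finitely many types. So each lies below a maximal one. There are finitely many maximal ones, since a finite product of ordinals has no infinite antichain.

Label $0$ and the coordinates of the maximal vectors increasingly by even integers, and apply Theorem \ref{t:plans}. A plan would give a cheap set by Lemma \ref{l:transfer}. So, on a large set, we get a realized vector $(t_a)$ that no realized vector exceeds in $p+1$ coordinates.

The letters with $t_a=t_*$ are covered by the single available task $(f^{-1}(a))$. Hence there are fewer than $1/\eps$ of them, and we discard them. Now no $p+1$ letters realize $(\cA_{t_a+1})$.

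Refutations are obtained from contractions. So if $t_a$ is finite, the set $E_a$ in such a refutation of $(\cA_{t_a+1})$ lies in $\cA_{t_a}$. (For $t_a=0$ it is empty, because $f$ takes the value $a$ on every $X_j$.) Thus at most $p$ letters have $t_a=0$, and by (L1) and (L2) the remaining letters with finite $t_a$ are covered by $p$ available tasks. There are therefore boundedly many of them. Discard them, pass to a subset, and reorder.
\end{proof}

Write $\cB_a=\cA_{t_a}$, $\cB_a^+=\cA_{t_a+1}$ and $\xi_a=\xi(t_a)$. By (L1) there is a list $L_a\in\cB_a^+$ of width at most $p$. We may assume that one of the following holds.
\begin{itemize}
\item[(I)] For some $\zeta$ we have $\xi_a\le\zeta$ and $\bS_\zeta\subseteq\cB_a$ for all $a$.
\item[(II)] All $\xi_a>1$, and $\cB_a^+\subseteq\bD_{\xi_c}\subseteq\cB_c$ whenever $a<c$.
\item[(III)] For some $\xi$ we have $\xi_a=\xi$ and $\cB_a=\bD_\xi$ for all $a$.
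\end{itemize}
Indeed, if the $t_a$ are equal, Wadge's lemma and Lemma \ref{l:mix} give (I) or (III). Otherwise apply Ramsey's theorem to the condition $\bS_{\xi_c}\subseteq\cB_a^+$ on pairs $a<c$, and drop the first letter. This gives (I) or (II).

\subsection{Ties of the first kind}

Assume (I). By Ramsey's theorem and Wadge's lemma we may assume that $M_\zeta(\cB_a)\subseteq\cB_c$ for all $a<c$, or that the reverse inclusion holds for all $a<c$. In the latter case drop the last letter and replace every $\cB_a$ by $\cB_1$. In both cases $L_a\in M_\zeta(\cB_a)$. We call them the \emph{separated} case and the \emph{equal} case.

A \emph{profile} consists of the limit $\pi$ of a $\zeta$-guess and a map $\Phi\colon X\to(\omega\cup\{\infty\})^B$ such that:
\begin{itemize}
\item $\Phi$ takes finitely many values on each fiber of $\pi$;
\item $\{\Phi_a\le r\}\in\cB_a$ for all $r<\omega$;
\item the sets $\{\Phi_a=\infty\}$ form a list of width at most $p$.
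\end{itemize}
A profile exists. Choose an $\omega$-valued $\pi$ such that each $L_a$ agrees with a member of $\cB_a$ on every fiber, and let $\Phi_a$ be $\infty$ on $L_a$ and $\pi$ elsewhere.

Let $\Psi(x)$ be the set of vectors lying below some value of $\Phi$ on the fiber of $x$. A profile $(\pi',\Phi')$ \emph{improves} $(\pi,\Phi)$ if $\pi'$ refines $\pi$, $\Phi'\le\Phi$, and there are a type $j$ and a contraction $z\colon X_j\to X_j$ with $\Psi(z(x))\not\subseteq\Psi'(x)$ for all $x\in X_j$. The next proof follows van Engelen--Miller--Steel \cite{EMS}.

\begin{lemma}
Some profile cannot be improved.
\end{lemma}

\begin{proof}
Otherwise there is an infinite sequence of improvements, with sets $\Psi_l$ and contractions $z_l$. The steps $l$ in some infinite set $I$ use the same type. Let $S$ be the shift on the infinite subsets of $I$. There are unique points $x_N$, continuous in $N$, with $x_N=z_{\min N}(x_{SN})$.

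Since the $\Psi_l$ decrease, we can choose in a Borel way
\[v(N)\in\Psi_{\min N}(x_N)\setminus\Psi_{\min SN}(x_{SN}).\]
Then $v(N)\not\le v(SN)$. By the Galvin--Prikry theorem there are $N$ and $a$ with $v_a(N)>v_a(SN)>v_a(S^2N)>\cdots$, which is impossible.
\end{proof}

Fix such a profile.

\begin{lemma}\label{l:slots}
There is a constant $q$ with the following property. For any fibers $P_1,\dots,P_q$ of $\pi$ there are $i\le q$, $N<\omega$, and a collection of \emph{slots}, each carrying a vector. For each $l\ne i$, at most $\eps b/(5q)$ slots carry values of $\Phi$ on $P_l$. At most $\eps b/5$ further slots carry the zero vector. For every $x\in P_i$ one can assign at most one letter to each slot, so that all $a$ with $\Phi_a(x)=\infty$ are assigned.

Moreover, let a slot carry $v$ and put $r_a=\min(v_a,N)$. Whether it receives $a$ depends only on $\min(\Phi(x),r_a+2)$ in the equal case. It depends only on $\min(\Phi_a(x),r_a+2)$ and $(\min(\Phi_c(x),N))_{c<a}$ in the separated case.
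\end{lemma}

\begin{proof}
Let $N$ exceed by at least $2$ all finite entries of the values of $\Phi$ on these fibers. Encode such a value $v$ by the integers $\min(v_a,N)$ in the equal case, and by $a(N+3)+\min(v_a,N)$ in the separated case.

Apply Theorem \ref{t:plans} with $\eps'=\eps/10$, and let $p'$ be its constant. Suppose it gives a $p'$-tie $y$ on at least $p+p'/\eps'$ letters. Discard the at most $p$ letters where $y$ encodes $\infty$. Given an encoded vector $u$, assign the letters with $u_a>y_a+1$ to $p'$ copies of $y$, in increasing order of $y_a$.

So, whether we get a plan or a tie, there is a constant $q$ such that any $q$ letters contain a nonempty \emph{block} $B'$ handled by at most $\eps'|B'|$ vectors. The decision to assign $a$ to $y$ depends only on $\min(u,y_a+2)$. This is the dependence claimed.

Remove blocks one at a time, each time using the values of $\Phi$ on the fibers not yet retired. Retire $P_l$ once it has supplied more than $\eps'b/q$ vectors. Then each fiber supplies at most $2\eps'b/q$ vectors. As at most $\eps'b$ vectors are used in total, some $P_i$ is never retired. The blocks using vectors from $P_i$ contain at most $\eps'b$ letters. Drop the slots of these blocks. Give each of their letters, and each of the fewer than $q$ leftover letters, its own zero slot.
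\end{proof}

\begin{proposition}
Case \textup{(I)} is impossible.
\end{proposition}

\begin{proof}
Let $j_*$ realize $(\cB_a)$, and let $j_1,\dots,j_q$ be other, distinct types. Let $Z_i\subseteq\prod_lX_{j_l}$ consist of the tuples whose fibers give the index $i$ in Lemma \ref{l:slots}. Apply (D) to $Z_i$, with the $i$-th coordinate against the others. If every $i$ gave a contraction, their joint fixed point would lie in no $Z_i$. So for some $i$ there are Lipschitz maps $g_l\colon X_{j_i}\to X_{j_l}$, with $g_i$ the identity, such that $(g_l(x))_l\in Z_i$ for all $x$.

The map $\rho=(\pi\circ g_l)_l$ is the limit of a $\zeta$-guess, and it determines the slots and the assignment rule. Pad with unused zero vectors, so that the number of slots belonging to each $l$, and the number of further slots, do not depend on $x$. Fix a slot, carrying $v(x)$. Let $A_a\subseteq X_{j_i}$ be the set where it receives $a$. For each $r<\omega$,
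\begin{equation}\label{e:meas}
A_a\cap\{r_a=r\}\in\cB_a.
\end{equation}
To see this in the equal case, split according to the finitely many values of $\min(\Phi,r+2)$. On each part the set agrees with a union of fibers of $\rho$. In the separated case split according to $\min(\Phi_a,r+2)$. On each part the set agrees with a member of $M_\zeta(\cB_{a-1})$, or with a union of fibers if $a=1$.

Thus $j_*$ performs the task $(A_a\cap\{r_a=0\})_a$, which settles the zero slots. If the slot belongs to $l$, we claim that $j_l$ performs the task $A_a'=A_a\cap\{r_a>0\}$. Otherwise there is a contraction $z\colon X_{j_l}\to X_{j_i}$ such that the sets $z^{-1}(A_a')$ cover $X_{j_l}$ and $f\ne a$ on $z^{-1}(A'_a)$. Refine $\pi$ by recording the type and, on $X_{j_l}$, the value of $\rho\circ z$. Put
\[\Phi_a'(y)=\min\big(\Phi_a(y),\,r_a(z(y))-1\big)\quad\text{for }y\in z^{-1}(A_a'),\]
and $\Phi'_a=\Phi_a$ elsewhere. By \eqref{e:meas} this is a profile.

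On the new fiber of $y\in X_{j_l}$ the vector $v\circ z$ is constant, and every point has a coordinate in which $\Phi'$ is smaller than this vector. Hence
\[v(z(y))\in\Psi(g_l(z(y)))\setminus\Psi'(y).\]
So $g_l\circ z$ witnesses an improvement, a contradiction.

Two maps per slot, and so at most $\eps b$ maps, handle all of $B$ on $X_{j_i}$. Since $j_1,\dots,j_q$ were arbitrary, at most $q$ types are exceptional. Thus $B$ is cheap, a contradiction.
\end{proof}

\subsection{Ties of the second kind}

Assume (II). Write $\Gamma_a(r)$ for the class $\Gamma(r)$ formed from $\cB_a$ and $\xi_a$. Let $\mathcal U_a\subseteq\Gamma_a(2)$ be given by the guesses whose second change, if it occurs, returns to $\emptyset$. These classes allow definitions by cases depending on finitely many sets from the algebras $\cB_c^+$, $c<a$.

\begin{lemma}\label{l:majority}
Let $(\Gamma,\Gamma')$ be $(\Gamma_a(r),\Gamma_a(4r))$ or $(\mathcal U_a,\mathcal U_a)$. For $E_1,\dots,E_N\in\Gamma$ there is $E\in\Gamma'$ with $E\subseteq\bigcup_iE_i$ that contains every point lying in at least $3N/4$ of the $E_i$.
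\end{lemma}

\begin{proof}
In the first case, record the $N$ current guesses whenever at least $N/4$ of them differ from the previous record. This happens at most $4r$ times. Guess the set of points lying in at least $N/2$ of the recorded sets. The last record has fewer than $N/4$ wrong entries, so both requirements hold.

In the second case, wait until at least $3N/4$ of the guesses have made their first change. Guess the set of points lying in at least $N/2$ of the sets then announced. Return to $\emptyset$ once more than $N/4$ guesses have made their second change.
\end{proof}

The next lemma replaces (L1). Its point is that the loss in complexity does not depend on $K$.

\begin{lemma}\label{l:narrow}
Let $(\Gamma_a,\Gamma_a')$ be pairs as in Lemma \ref{l:majority}. If $K$ is a constant and no $K$ letters realize $(\Gamma_a)$, then there is a list of width $o(b)$ whose complements lie in the classes $\Gamma'_a$.
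\end{lemma}

\begin{proof}
Fix a refutation $(E^P_a)_{a\in P}$ for each $K$-set $P$. A set $S\subseteq[a,b]$ is \emph{dead} at $(x,a)$ if some $K$-set $P$ has $P\cap[a,b]=S$ and $x\notin E_c^P$ for all $c\in P$ below $a$. Let $H_r(x,a)$ be the family of $r$-subsets of $[a,b]$ that are not dead. These families decrease with $a$. Always $H_0=\{\emptyset\}$ and $H_K=\emptyset$.

Fix $0<\eta<1$. Let $r=r(x,a)<K$ be largest with $|H_r(x,a)|\ge(\eta b)^r$. Call $a$ \emph{exceptional} for $x$ if at least $(\eta b)^r/4$ members of $H_{r+1}(x,a)$ contain $a$. For each value of $r$ there are at most $4\eta b$ exceptional letters. Indeed, the members in question have least element $a$, and all belong to the first family $H_{r+1}$ with this value of $r$, which has fewer than $(\eta b)^{r+1}$ members.

Suppose that $a$ is not exceptional. For large $b$, at least $(\eta b)^r/2$ sets $S\in H_r(x,a)$ omit $a$ and have $\{a\}\cup S$ dead. Choose a witness $P(S)$ for each, and apply Lemma \ref{l:majority} to the sets $E_a^{P(S)}$. Use the resulting set to decide whether $x\in E_a$. If $a$ is exceptional, put $x\notin E_a$. All choices depend on finitely many sets belonging to earlier letters, so $E_a\in\Gamma'_a$. Clearly $f\ne a$ on $E_a$.

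If $a$ is not exceptional and $x\notin E_a$, then a quarter of these sets $S$ are dead at $(x,a+1)$. So $H_r$ loses at least $(\eta b)^r/8$ members, which can happen at most $8\eta^{-r}$ times. The list $(X\setminus E_a)$ therefore has width at most $K(4\eta b+8\eta^{-K})$.
\end{proof}

\begin{proposition}
Case \textup{(II)} is impossible.
\end{proposition}

\begin{proof}
A \emph{request} for $a$ is a $\xi_a$-guess that starts undefined and changes at most once, to a member of $\cB_a$. Let $A_a$, respectively $N_a$, be the set of $x$ where the limit is defined and contains, respectively omits, $x$. Let $\mathcal V$ be the pattern of all tasks $(A_a\cap\bigcap_{c<a}N_c)_a$ arising from requests.

We may assume that each of the patterns $\mathcal V$, $(\bS_{\xi_a})$, $(\bP_{\xi_a})$, $(\mathcal U_a)$ either is realized on $B$ or \emph{fails}, meaning that for some constant $K$ no $K$ letters realize it. In each of the following cases we find a cheap set.

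\emph{Case 1: $\mathcal V$ fails.} In a refutation $(E_a)$, the request for $a$ is defined outside the earlier sets $E_c$. By Lemma \ref{l:mix}, $E_a\in\cB_a$. Now argue as in (L1) and use (L2).

From now on $\mathcal V$ is realized. As in (L2), if the sets $X\setminus N_a$ have width $r$, then $r$ available tasks cover $(A_a)$. The $i$-th task uses the given request for $a$ where exactly $i-1$ earlier letters have $x\notin N_c$, and guesses $\emptyset$ elsewhere.

\emph{Case 2: exactly one of $(\bS_{\xi_a})$ and $(\bP_{\xi_a})$ fails.} Apply (L1) to that pattern and (L2) to the other.

\emph{Case 3: both fail.} There are lists $S_a\in\bS_{\xi_a}$ and $P_a\in\bP_{\xi_a}$ of bounded width. Wait until $x\in S_a$ or $x\notin P_a$ is witnessed, and guess $X$ or $\emptyset$ accordingly. Then $f^{-1}(a)\subseteq A_a$ and $X\setminus N_a\subseteq S_a\cup P_a$. So boundedly many tasks suffice.

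\emph{Case 4: both are realized and $(\mathcal U_a)$ fails.} Lemma \ref{l:narrow} gives a list of width $o(b)$ with complements in $\mathcal U_a$. Split each set of the list according to whether the guess for its complement changes zero, one or two times. The first part is in $\bP_{\xi_a}$ and the third is in $\bS_{\xi_a}$. The second lies in the set $A_a$ of the request that guesses the complement of the first announced set, and for this request $X\setminus N_a$ is contained in the list. So $o(b)$ tasks suffice.

\emph{Case 5: $(\mathcal U_a)$ is realized.} By Proposition \ref{p:tie} there is $N$ such that no $p+1$ letters realize $(\Gamma_a(N))$. Apply Lemma \ref{l:groups}, with $G=p+\lceil50/\eps\rceil$, to the $u\in\{0,\dots,N\}^B$ for which $(\Gamma_a(u_a))$ is realized. Delete from each group the at most $p$ letters with $\gamma_a=N$, and replace $B$ by the union of the groups. No $8G+1$ letters realize $(\Gamma_a(\gamma_a+1))$. So Lemma \ref{l:narrow} gives a list $L'_a\in\Gamma_a(4\gamma_a+5)$ of width $o(b)$.

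Cut the changes of the guess for $L'_a$ into consecutive runs. This writes $L_a'$ as a union of $13$ sets from $\Gamma_a(\gamma_a)$ if $\gamma_a\ge2$, and of $9$ sets from $\mathcal U_a$ otherwise. So $22$ available tasks per group cover the first letter $a$ of the group with $x\in L'_a$. The sets
\[\textstyle\bigcup\{L'_c:c<a\text{ in the group of }a\}\]
lie in $\cB_a$ and have width $o(b)$, so (L2) covers them. In total we use fewer than $\eps b$ tasks.
\end{proof}

The next proposition, together with Theorem \ref{t:plans}, completes the proof of Theorem \ref{t:cover}.

\begin{proposition}\label{p:third}
Case \textup{(III)} is impossible.
\end{proposition}

\section{Proof of Proposition \ref{p:third}}

Assume (III). Guesses for sets in $\Gamma(r)$ can now be taken with values $\emptyset$ and $X$. We first translate the problem into one about words. We then show that a word in which different letters occur at different times gives a cheap set. If there is no such word, we find monotone words and use those.

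\subsection{Words and rates}

An \emph{online list} on $B'\subseteq B$ is a $\xi$-guess $\Lambda_t(x)\subseteq B'$ whose limit contains $f(x)$ whenever $f(x)\in B'$. Finitely many refutations give an online list: take the letters not excluded by the current guesses. If the limit always has at most $r$ letters, we can make this true at every stage. To do so, start with the empty list and ignore the stages with more than $r$ letters.

A finite word $w$ is \emph{realized} if the pattern of tasks $A_a=\{x:w_{\kappa(x)}=a\}$ is realized, where $\kappa$ ranges over the limits of nondecreasing $\xi$-guesses of a position in $w$. Subsequences of realized words are realized. A \emph{pursuer} is a pointer that moves forward along a fixed realized word.

Suppose that an algorithm reads an online list on $B'$, acts only when the list changes, and moves at most $\eps|B'|$ pursuers so as to occupy all letters of the current list. The positions of the pursuers are then $\xi$-guesses, so $B'$ is cheap.

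\begin{lemma}\label{l:history}
There is an online list $\Lambda$ on $B$, of size at most $p$ at every stage, such that for all $x$ and $t$ every word in $\Lambda_0(x)^*\Lambda_1(x)^*\cdots\Lambda_t(x)^*$ is realized.
\end{lemma}

\begin{proof}
By Higman's lemma there are finitely many minimal non-realized words. Use refutations of these, together with the list $(L_a)$. Suppose that such a word $w=w_1\cdots w_r$ has $w_i\in\Lambda_{t_i}(x)$ for some $t_1\le\dots\le t_r$. The position guessed in its refutation at stage $t_i$ is not $i$. By induction it exceeds $i$, which is impossible for $i=r$.
\end{proof}

Let $s$ and $\delta_0$ be as in Lemma \ref{l:exp}.

\begin{lemma}\label{l:rates}
We may assume that there are constants $C,p_1$ and positive integers $\theta_a$ such that:
\begin{itemize}
\item[(a)] every $s$ letters realize $(\Gamma(\lfloor\theta_a/C\rfloor))$;
\item[(b)] no $p_1$ letters realize $(\Gamma(\theta_a))$;
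\item[(c)] either all $\theta_a$ equal one number $\theta$, or $\theta_1\ge b$ and $\theta_{a+1}\ge b^2\theta_a$ for all $a<b$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $N$ such that no $p+1$ letters realize $(\Gamma(N))$. Put $K=s(p+1)^2$, and let $b_0$ letters suffice for this $K$ in Theorem \ref{t:plans}. Consider the classes $\Gamma_0=\{\emptyset\}$ and $\Gamma_t=\Gamma(C_0^t)$ for $1\le t\le N$. If the constant $C_0$ is large enough in terms of $b_0$, then by Lemma \ref{l:transfer} the plans provided by Theorem \ref{t:plans} give cheap sets. So any $b_0$ letters contain a $K$-set with a $p$-tie. By Ramsey's theorem we may assume that every $K$-set has one.

Apply Lemma \ref{l:groups}, with $G=2p+1$, to the $u\in\{0,\dots,N\}^B$ for which $(\Gamma(u_a))$ is realized. Keep $p+1$ letters with $\gamma_a<N$ in each group. Then (b) holds for $\theta_a=\gamma_a+1$ and $p_1=8G+1$.

Take any $s(p+1)$ groups and a tie $y$ on their union. Each group realizes $(\Gamma(\gamma_a))$, so it contains a letter with $\gamma_a<C_0^{y_a+2}$. These letters jointly realize $(\Gamma(\lfloor\gamma_a/C_0^2\rfloor))$, and $s$ of them have the same position in their groups. Now apply Ramsey's theorem to $s$-sets of groups, once for each position. We obtain a position and a large set of groups such that any $s$ of their letters in that position realize this pattern. This gives (a).

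Finally, pass to a large subset on which the $\theta_a$ either grow as in (c) or differ by factors of at most $2$. In the latter case replace them by their maximum. The constant $C=4C_0^2$ works.
\end{proof}

\subsection{Timed words}

A \emph{timed word} is a realized word whose positions carry nondecreasing real times. Let $U_a$ be the set of $\tau$ such that $a$ occurs at a time in $(\tau,\tau+1/\theta_a]$. For a set $S$ of letters put $U_S=\bigcup_{a\in S}U_a$. We write $|U|$ for Lebesgue measure.

\begin{lemma}\label{l:timed}
There is a constant $H$ such that for all constants $K$ and $c>0$ there is a constant $K^*$ with the following property. Far enough along the sequence, there are no timed word and set $B_0$ of $K^*$ letters with $|U_a|\ge c|U_{B_0}|$ for all $a\in B_0$ and $|U_S|\ge H$ for all $K$-sets $S\subseteq B_0$.
\end{lemma}

\begin{proof}
Take rapidly increasing constants $K=K_0,K_1,\dots,K_I=K^*$, where $1.01^I>1/c$. Suppose that such a word exists. Let $h_i$ be the least value of $|U_S|$ over $K_i$-sets $S\subseteq B_0$. For some $i$ we have $h_{i+1}\le1.01h_i$. Let $B'$ attain $h=h_{i+1}\ge H$. Delete the complement of $U_{B'}$ from the time axis, so that $U_{B'}$ becomes $[0,h)$. Every point of $U_a$ is still followed by an occurrence of $a$ within time $1/\theta_a$. We show that $B'$ is cheap.

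Let $d=\lfloor\eps|B'|/2\rfloor$. Split $B'$ into blocks of a suitable bounded size, and use refutations from Lemma \ref{l:rates}(b) within each block. This gives an online list on $B'$ of size at most $d/12$, which each letter $a$ leaves at most $C_1\theta_a$ times. The constant $C_1\ge1$ depends only on $\eps$ and $p_1$. Put $H=1080C_1/\eps$.

We use two pools of $d$ pursuers on the given word, and a clock $\tau\in[0,h/2]$. A pursuer with offset $o$ is \emph{scheduled} at $\tau+o$. Choose the offsets independently and uniformly, from $[0,h/2]$ for the first pool and from $[-h/2,h]$ for the second. Call $\tau$ \emph{good} if:
\begin{itemize}
\item for every $K_i$-set $S\subseteq B'$, more than $d/2$ pursuers of the first pool are scheduled in $U_S$;
\item for every $a\in B'$, at least $K_i$ pursuers of the second pool are scheduled in $U_a$.
\end{itemize}
A pursuer of the first pool misses $U_S$ with probability at most $1/50$. One of the second pool hits $U_a$ with probability at least $c/2$. As $K_{i+1}$ is much larger than $K_i$, Chernoff's bound and a union bound show that each $\tau$ is good with probability at least $9/10$. Fix offsets for which the other times have measure at most $h/10$.

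To \emph{assign} $a$ at time $\tau$, look for a free pursuer of the first pool with an occurrence of $a$ at most $2/\theta_a$ after its scheduled time. If there is one, move it there and keep it assigned for time $2/\theta_a$. Otherwise do the same in the second pool, with $1/\theta_a$ in place of $2/\theta_a$. A free pursuer has never passed an occurrence later than its scheduled time, so these moves go forward. An assignment of $a$ is \emph{recent} for time $3/\theta_a$ after it is made.

Whenever the current list has an unassigned letter, consider such a letter $a$ with $\theta_a$ least. Let the clock run if one of the following holds:
\begin{enumerate}
\item the time is not good;
\item there are more than $d/2$ recent assignments;
\item some letter $e$ with $\theta_e>\theta_a$ is assigned.
\end{enumerate}
Otherwise assign $a$. Once all letters of the list are assigned, stop the clock and wait for the next list.

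We check that the second pool has a suitable free pursuer when needed. If not, there is a set $S$ of $K_i$ letters currently assigned to that pool. Consider a pursuer of the first pool scheduled in $U_e$, where $e\in S$. When $e$ was assigned, less than $1/\theta_e$ ago, this pursuer was within $2/\theta_e$ of an occurrence of $e$. So it was then assigned to a letter $e'$, and $\theta_{e'}\le\theta_e$ by (3). That assignment is still recent. As the time is good, there are more than $d/2$ recent assignments, contrary to (2).

It remains to see that the clock never reaches $h/2$. Rule (1) costs at most $h/10$.

Each letter has at most three recent assignments. So under (2), at least $d/12$ letters $e$ have left the list within the last $3/\theta_e$. Thus (2) costs at most $36C_1|B'|/d\le h/10$.

Rule (3) matters only when the $\theta_a$ grow. Each time $a$ waits to be assigned, it costs at most $2/\theta_{a+1}$, since no later letter is assigned in the meantime. This happens at most $h\theta_a+2$ times. By Lemma \ref{l:rates}(c) the total cost is $o(h)$.
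\end{proof}

By inclusion--exclusion we have the following consequence.
\begin{itemize}
\item[$(*)$] For every $c>0$ there is $z>0$ such that no timed words of bounded duration have $|U_a|\ge c$ and $|U_a\cap U_e|\le z$ for all distinct $a,e$ in a large set.
\end{itemize}
Indeed, take $K=\lceil2H/c\rceil$ and $z=H/K^2$. Note that $z$ does not depend on the bound on the duration.

When all $\theta_a=\theta$, a \emph{supply} on $B'$ with constant $c\in(0,1)$ is a realized word cut into $N$ consecutive \emph{segments}, where $c\theta\le N\le\theta/c$, such that every letter of $B'$ occurs in at least $cN$ segments.

\begin{lemma}\label{l:supply}
We may assume that all $\theta_a=\theta$ and that there is a supply on $B$.
\end{lemma}

\begin{proof}
Suppose first that the $\theta_a$ are bounded, and hence equal. A refutation of $(\bS_\xi)$ consists of $\bD_\xi$ sets. So if no large set realized $(\bS_\xi)$, then (L1) and (L2) would make $B$ cheap. Hence we may assume that $B$ realizes it. The $l$-th letter ever to appear in $\Lambda$ defines a task of this pattern. As $B$ is not cheap, more than $\eps b$ letters appear for some $x$. By Lemma \ref{l:history} they form a supply with one segment.

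Now suppose that $\min_a\theta_a\to\infty$. We run a version of Young's caching algorithm \cite{Young} on $\Lambda$. A letter $a$ is \emph{present} for time $1/\theta_a$ after it is written. While some letter of the current list is absent, write it if fewer than $\lfloor\delta_0b\rfloor$ letters are present, and otherwise let the clock run. By Lemma \ref{l:history}, the letters written form a timed word.

Let $c_0=1/(4C)$. If the clock stays below $c_0$ for every $x$, then $a$ is written at most $c_0\theta_a+1$ times. Match the present letters to servers using Lemma \ref{l:exp}. The set where a given server ends up matched to $a$ lies in $\Gamma(\lfloor\theta_a/C\rfloor)$. So $B$ is cheap by Lemma \ref{l:rates}(a).

Thus the clock reaches $c_0$ for some $x$; stop it there. While it ran, $\lfloor\delta_0b\rfloor$ letters were present. Hence a constant fraction of the letters $a$ were written at least $c_1\theta_a$ times, for a constant $c_1>0$. Occurrences of $a$ are at least $1/\theta_a$ apart. If all $\theta_a=\theta$, cutting time into intervals of length $1/\theta$ gives a supply.

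If the $\theta_a$ grow, multiply all times by a constant $Q\ge1$. For these letters $c_1\le|U_a|\le c_0+1$. For $a<e$, an interval of length $1/\theta_a$ meets at most $\theta_e/(Q\theta_a)+2$ of the intervals forming $U_e$. Therefore
\[|U_a\cap U_e|\le(c_0+1)(1/Q+2\theta_a/\theta_e).\]
For large $Q$ this contradicts $(*)$.
\end{proof}

\subsection{Monotone words}

\begin{lemma}\label{l:increasing}
We may assume that there is a supply on $B$ whose segments are increasing.
\end{lemma}

\begin{proof}
Take a supply with constant $c$, and keep one occurrence of each letter in each segment. Let $z$ be given by $(*)$ for $c^2$. Fix $r$. Color a set $P\cup\{a,e\}$, where $|P|=r$ and $P<a<e$, red if more than $czN$ segments contain $a$ and $e$ with no letter of $P$ between them. Color it blue otherwise.

Suppose that there is a large homogeneous blue set. Cut the segments at the occurrences of its first $r$ letters, and place the resulting pieces at consecutive multiples of $1/\theta$. The duration is bounded. The other letters of the set satisfy $|U_a|\ge c^2$ and $|U_a\cap U_e|\le z$, contradicting $(*)$.

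So there is a homogeneous red set of size $2r+1$. Let $a_1<\dots<a_r<e$ be its last elements. For each $i$, more than $czN$ segments contain $a_i$ and $e$ with none of $a_1,\dots,a_{i-1}$ between them. Within one segment, the $a_i$ with this property that precede $e$ appear in increasing order, and those that follow $e$ appear in decreasing order. For one of the two directions, half of the $a_i$ appear in this way in at least $czN/2$ segments. As $r$ is arbitrary, we are done, after reversing the order of the letters if necessary.
\end{proof}

We need an online version of a familiar consequence of the Erd\H{o}s--Szekeres theorem.

\begin{lemma}\label{l:online}
A sequence of distinct elements of $\{1,\dots,M\}$ can be partitioned online into $o(M)$ increasing and $o(M)$ decreasing subsequences, with the direction of each fixed in advance.
\end{lemma}

\begin{proof}
Fix $0<\alpha<1$ and an integer $L>48/\alpha^3$. Put $D=\lceil L/\alpha\rceil$ and $W_0=\lceil4(D+1)/\alpha\rceil$. For each $W=2^lW_0$ with $0\le l<L$, place a pointer of \emph{reach} $W$ at every multiple of $D$ in $[0,M]$. This uses at most $\alpha M+L$ pointers. When $u$ arrives, move to it some pointer lying in $[u-W,u)$, where $W$ is the reach of that pointer. If there is none, reject $u$. Each pointer collects an increasing subsequence.

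We claim that for large $M$ there is no increasing sequence $Z$ of at least $\alpha M$ rejected elements. First-fit then splits the rejected elements into at most $\alpha M$ decreasing subsequences, proving the lemma.

Given such a $Z$, cut it at its gaps longer than $W$ into $n_W\le M/W+1$ runs. Since all elements of $Z$ are rejected, a pointer of reach $W$ that starts within the span of a run gets at least to its end. For a run of diameter $\lambda$, these pointers travel at least $(\lambda-D)_+^2/(2D)$ in total. The sum of $(\lambda-D)_+$ over the runs is at least $\alpha M-(D+1)n_W\ge\alpha M/2$. By Cauchy--Schwarz, the pointers of reach $W$ make at least $\alpha^2M^2/(8DWn_W)$ moves.

Since the reaches double, $\sum_WWn_W\le2M+\sum_WW\le3M$. By Cauchy--Schwarz again, the total number of moves is at least
\[\frac{\alpha^2ML^2}{24D}\ge\frac{\alpha^3ML}{48}>M,\]
which is impossible.
\end{proof}

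Split $B$ into a constant number $M$ of intervals of size at most $\lceil b/M\rceil$, called \emph{cells}. An increasing \emph{sweeper} is a pointer that may visit any letters lying in strictly increasing cells. Decreasing sweepers are defined likewise. Our final algorithm runs in \emph{passes}, with fresh sweepers in each pass.

\begin{lemma}\label{l:sweep}
For all constants $c,H_1,\eps'>0$ there is $\beta>0$, independent of $M$, with the following property. Suppose that $B'\subseteq B$ has a supply with constant $c$ whose segments all visit the cells in weakly increasing order. Then $\eps'b$ pursuers can simulate $\beta b$ increasing sweepers on $B'$ in each of $H_1\theta$ passes. The same holds with ``decreasing'' in place of ``increasing''.
\end{lemma}

\begin{proof}
Choose independent uniform shifts $o_1,o_2,\dots$ modulo $N$. Let $m_j(t)$ count the letters of $B'$ missing from all of the segments $t+o_1,\dots,t+o_j$. With $\lambda=\sqrt{1-c}$, the expectation of $\sum_{j\ge0}\lambda^{-j}m_j(t)$ is at most $b/(1-\lambda)$. So we can fix shifts such that at least half of the $t$ satisfy
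\[m_j(t)\le u_j:=2\lambda^jb/(1-\lambda)\quad\text{for all }j.\]

Use one such $t$ per pass, in increasing order. Team $j+1$ works in segment $t+o_{j+1}$. It is responsible for the letters of that segment missed by the earlier teams, of which there are at most $u_j$. If $u_j\le\beta b$, the team puts one pursuer on each of them for the whole pass. Otherwise it has one pursuer for each sweeper, which copies that sweeper's visits to these letters.

Doubling the teams deals with the wrap-around modulo $N$, and $\lceil2H_1/c\rceil$ copies of the whole arrangement suffice for all passes. So the number of pursuers is at most $2\lceil2H_1/c\rceil\sum_j\min(\beta b,u_j)$. This is at most $\eps'b$ for small $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:third}]
Let $1/\delta$ be a large constant integer. Cut the run of $\Lambda$ into \emph{phases}, starting a new phase when the next list would bring the number of letters seen in the current phase above $\delta b$. A phase closed for this reason has more than $\delta b/2$ letters.

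There are at most $4H\theta/\delta$ such phases. Otherwise place them at consecutive multiples of $1/\theta$. At least $\delta b/4$ letters occur in a $\delta/4$ fraction of them, contradicting Lemma \ref{l:timed} with $K=1$.

A \emph{demand} is the first appearance of a letter in a phase. It suffices to send a sweeper to each demand and keep it there until the phase ends. Let a pass consist of $1/\delta$ phases, so that it has at most $b$ demands. Put $H_1=4H+2$. We make two simplifications.

First, given a constant $Q$, a letter demanded more than $Q$ times in a pass gets its own sweeper for the rest of the pass. This costs $b/Q$ sweepers. Call the first $Q$ demands of each letter \emph{regular}.

Second, at the cost of $\delta b$ spare sweepers per cell and direction, we can ignore the need to wait until the phase ends. After serving a demand, a sweeper exchanges roles with a spare of that cell that has not been used in the current phase.

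Let $3\beta$ be given by Lemma \ref{l:sweep} for the supply of Lemma \ref{l:increasing} and $\eps'=\eps$. Take $Q=\lceil1/\beta\rceil$ and $\delta\le\beta/M$. Serve the regular demands with increasing sweepers by first-fit. This needs more than $\beta b$ sweepers only if there are more than $\beta b$ regular demands in weakly decreasing cells. If the next list would cause this, \emph{interrupt} the pass, and begin a new pass and phase with that list. Each pass uses at most $3\beta b$ sweepers. So if there are always fewer than $\theta$ interruptions, then there are at most $H_1\theta$ passes, and $B$ is cheap.

Hence some $x$ gives $\theta$ interruptions. By Lemma \ref{l:history} there is a realized word of $\theta$ segments, each visiting the cells in weakly decreasing order and containing at least $\beta b/Q$ letters. This is a supply with constant $c'=\beta/(2Q)$ on a set $B'$ of at least $c'b$ letters. The constant $c'$ does not depend on $M$ or $\delta$.

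By Lemma \ref{l:sweep} there is $\beta'>0$, also independent of $M$ and $\delta$, such that $\eps c'b$ pursuers simulate $\beta'b$ sweepers of each direction on $B'$. Run the passes again without interruptions, ignoring letters outside $B'$, and with $Q'=\lceil3/\beta'\rceil$ in place of $Q$. Put the $l$-th regular demand of each cell into the $l$-th stream. There are at most $Q'\lceil b/M\rceil$ streams, and each visits distinct cells. By Lemma \ref{l:online}, the number of sweepers needed in each direction is at most
\[b/Q'+Q'\lceil b/M\rceil\,o(M)+M\delta b.\]
This is at most $\beta'b$ if $M$ was chosen large enough and then $\delta$ small enough. Thus $B'$ is cheap, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t:plans}}\label{s:plans}

This section is purely finite and does not use the sequence of counterexamples. Let $s$ be as in Lemma \ref{l:exp}, and put $G=s\lceil2/\eps\rceil$ and $p=8G$. Assume that no $B'\subseteq B$ has a plan of size at most $\eps|B'|$. We find a tie in three steps. Each step passes to a subset, which can be made as large as we wish by starting with enough letters.

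\emph{Step 1.} For a set $S$ of letters let $\nu(S)=\max_{x\in\cX}\min_{a\in S}x_a$. By Ramsey's theorem, and after possibly reversing the order, we may assume that $\nu(S)=\nu(S')$ for all $s$-sets $S<S'$, or that $\nu(S)<\nu(S')$ for all of them. Choose letters and $s$-sets $a_1<S_1<a_2<S_2<\cdots$, put $t_i=\nu(S_i)$, and rename $a_i$ as $i$. Then any $s$ letters above $i$ have $\nu\ge t_i$. Also, every $x\in\cX$ exceeds $t_i$ at fewer than $s$ letters up to $i$.

Fix $K'$. Color a set $\{i\}\cup S$, where $i<S$ and $|S|=K'$, according to whether $\nu(S)\ge t_i-1$. Suppose that this fails throughout a sufficiently large homogeneous set, with least element $i$. Then every $x$ is at least $t_i-1$ at fewer than $K'$ of its other letters. Match these letters to the servers of Lemma \ref{l:exp}, and give each server a vector that is at least $t_i$ on its neighbors. This is a forbidden plan.

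So there are arbitrarily large homogeneous sets of the other kind. Keep an initial part of one and rename again. We obtain letters $0,\dots,N-1$, with $N$ as large as we wish, integers $\tau_i$, and vectors $z^i\in\cX$ such that
\[z_a^i>\tau_i\quad\text{for all }a\ge i.\]
Here $\tau_i+2$ is the value of $t$ at the letter preceding $i$ in the homogeneous set. If the $\tau_i$ are all equal, then $z^0$ is an $s$-tie, and we are done. Otherwise they increase strictly, and
\begin{equation}\label{e:few}
|\{a\le i:x_a\ge\tau_{i+4}\}|<s\quad\text{for all }x\in\cX.
\end{equation}

\emph{Step 2.} A \emph{ladder} for $x$ is a sequence $c_1<c_2<\cdots$ of letters with $x_{c_{l+1}}\ge\tau_{c_l+1}$ for all $l$. We claim that for any given $L$, some $x\in\cX$ has a ladder of length $L$.

Suppose not. Let $M=\lceil L/\eps\rceil$, use the first $M^L$ letters, and put $w_r=M^{L-r}$. For $1\le r\le L$ and every letter $i$ that is a multiple of $w_{r-1}$, reserve $w_r$ copies of $z^i$. These are $LM^{L-1}\le\eps M^L$ vectors.

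Given $x$, start with $r=1$ and $i=0$. Let $c_r$ be the least letter $c\ge i$ with $x_c\ge\tau_i$, and stop if there is none. Let $i'$ be the least multiple of $w_r$ above $c_r$. Assign the letters in $[c_r,i')$ to the copies reserved for $(r,i)$, and continue with $r+1$ and $i'$.

The $c_r$ form a ladder, so the process stops in time. Decisions about copies of $z^i$ depend only on $\min(x,\tau_i)$. A letter $a$ passed over at $i$ has $x_a<\tau_i<z_a^i$. So this is a forbidden plan, and the claim holds.

Let $y$ have a long ladder, and keep every fifth letter of it. If $a<c$ are kept, then $y_c-1\ge\tau_{a+4}$. So by \eqref{e:few}, among the letters kept,
\begin{equation}\label{e:ladder}
|\{a<c:x_a\ge y_c-1\}|<s\quad\text{for all }c\text{ and all }x\in\cX.
\end{equation}

\emph{Step 3.} Apply Lemma \ref{l:groups} to these letters. If some $x$ has $x_a\ge\gamma_a-1$ at $K$ letters, then it is a $p$-tie on them. Suppose that no $x$ does.

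Discard the at most $8G$ groups on which $y$ exceeds $\gamma$ somewhere. In a remaining group, join $a<c$ if $\gamma_a\ge y_c-1$. Applying \eqref{e:ladder} to the vector of the group shows that each letter has fewer than $s$ earlier neighbors. So we can shrink each group to $G/s\ge2/\eps$ letters with
\[\gamma_a<y_c-1<\gamma_c\quad\text{whenever }a<c.\]
Let $B'$ be the union of the shrunken groups.

Given $x$, assign to the vector of each group the first letter $a$ of the group with $x_a\ge\gamma_a-1$, if there is one. This decision depends only on $\min(x,\gamma_a-1)$. There are at most $KG$ letters $c$ that follow such a letter in their group, and whether $c$ is one of them depends only on $\min(x,y_c-1)$. Assign them to $KG$ copies of $y$, in increasing order of $y_c$. Every unassigned letter has $x_a<\gamma_a-1$.

This is a plan on $B'$ of size at most $\eps|B'|/2+KG\le\eps|B'|$. The contradiction proves the theorem.\qed

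\end{document}
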